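\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cqed}{\renewcommand{\qedsymbol}{$\lrcorner$}}
\let\le\leqslant
\let\ge\geqslant

\title[Nebulas and ordered star forests]{Nebulas and ordered star forests: Polynomial Erd\H{o}s--Hajnal bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a tournament $H$. Must every tournament with no copy of $H$ have a transitive subtournament of polynomial size? This is the tournament form of the Erd\H{o}s--Hajnal problem. A \emph{nebula} is a tournament whose vertices can be ordered so that the backward arcs form a star forest. A conjecture stated by Choromanski in 2014 asserts that the answer is positive for every nebula. It was known under various restrictions on the relative positions of the stars.

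We prove the conjecture in full. More generally, we show that for any two ordered star forests $F_1$ and $F_2$, every $n$-vertex ordered graph with no induced copy of $F_1$ or of the complement of $F_2$ has a clique or a stable set of size $n^{\Omega(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a tournament $H$. How large a transitive subtournament can we find in an $n$-vertex tournament with no copy of $H$? We say that $H$ has the \emph{Erd\H{o}s--Hajnal property} if the answer is at least $n^{\eps}$, for some $\eps>0$ depending only on $H$. Alon, Pach, and Solymosi \cite{APS} proved that the conjecture of Erd\H{o}s and Hajnal \cite{EH} on graphs with a forbidden induced subgraph is equivalent to the assertion that every tournament has this property.

\smallskip

Much of the work on this question is phrased in terms of vertex orderings. Given an ordering of a tournament, its \emph{backedge graph} joins $u<v$ whenever the arc between them goes from $v$ to $u$. A tournament is a \emph{nebula} if one of its backedge graphs is a star forest. Berger, Choromanski, and Chudnovsky \cite{BCC} proved the Erd\H{o}s--Hajnal property for \emph{galaxies}, the nebulas with such an ordering in which no center lies between two leaves of a common star. This condition was relaxed by Choromanski \cite{Cho15} and by Zayat and Ghazal \cite{ZG}. The conjecture that no condition is needed, that is, that every nebula has the Erd\H{o}s--Hajnal property, appears in \cite[1.6]{Cho18} and again in \cite[Conjecture~3]{ZG}.

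The question has a more general version for ordered graphs, in which we forbid an ordered forest and the complement of another as induced subgraphs. Without the order, this forces two linear-size sets that are complete or anticomplete to each other \cite{CSSS}, and a polynomial bound follows by recursion. With the order this approach fails. A construction of Fox \cite{Fox} shows that the largest such sets can have size $O(n/\log n)$, already for a star forest on four vertices (see \cite{SSS}). Scott, Seymour, and Spirkl \cite{SSS} obtained sets of size $n^{1-o(1)}$ for all ordered forests, which is not enough for a polynomial bound.

Polynomial bounds were proved by Pach and Tomon \cite{PT} for monotone paths. Nguyen, Scott, and Seymour \cite{NSS} extended this to all ordered graphs that can be built by substitution and by adding a first or last vertex of degree at most one. Their theorem covers many nebulas, for instance those in which every center precedes its leaves. It does not cover all ordered star forests, as Figure~\ref{fig:example} shows.

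\begin{figure}[htb]
\centering
\begin{tikzpicture}[scale=0.9]
\foreach \u/\v in {1/4,1/7} \draw[thick,blue] (\u,0) to[bend left=45] (\v,0);
\foreach \u/\v in {3/9,6/9} \draw[thick,red] (\u,0) to[bend left=45] (\v,0);
\foreach \u/\v in {2/5,5/8} \draw[thick,green!50!black] (\u,0) to[bend left=45] (\v,0);
\foreach \i in {1,...,9} \fill (\i,0) circle (0.08);
\end{tikzpicture}
\caption{An ordered star forest, drawn from left to right. It is not obtained by substitution, and its first and last vertices have degree two.}
\label{fig:example}
\end{figure}

Here we prove a polynomial bound for all ordered star forests (Theorem~\ref{th:main}), and deduce that every nebula has the Erd\H{o}s--Hajnal property (Corollary~\ref{cor:nebula}).

The proof classifies pairs of vertices. We cover them greedily by complete and anticomplete pairs of sets, and group them by the size of the piece that covers them. We call the resulting groups \emph{flat sets}. One half of the proof shows that when a star forest is forbidden, few $k$-tuples of vertices have all their pairs in a given flat set. The other half shows that this is enough to split the graph recursively. A linear-size complete or anticomplete pair need not exist at every step, but the steps where we fail to find one cost only a factor $\sqrt n$ in total.

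\subsection*{Organization of the paper}
Section~\ref{sec:prelim} fixes the notation. In Section~\ref{sec:flat} we define flat sets, state their main property (Theorem~\ref{th:few}), and derive from it our results on ordered graphs and tournaments. Section~\ref{sec:stars} contains the proof of Theorem~\ref{th:few}, and Section~\ref{sec:discussion} lists some remaining questions.

\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the binary logarithm and $[k]$ for $\{1,\dots,k\}$. The only external result we use is Ramsey's theorem: for all $q$ and $m$, if the $q$-subsets of a large enough set are colored with two colors, then some $m$-subset has all its $q$-subsets of the same color.

\subsection*{Ordered graphs}
An \emph{ordered graph} is a finite graph whose vertex set is linearly ordered. Its induced subgraphs and its complement $\overline G$ inherit the order. A \emph{copy} of $F$ in $G$ is an induced subgraph of $G$ that is isomorphic to $F$ by an order-preserving map, and $G$ is \emph{$F$-free} if there is no such copy. A \emph{star} is a graph $K_{1,d}$ with $d\ge0$, with a specified \emph{center} adjacent to its $d$ \emph{leaves}. An \emph{ordered star forest} is a disjoint union of stars, ordered arbitrarily.

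A pair of vertices $(u,v)$ is \emph{increasing} if $u<v$. A pair $(P,Q)$ of disjoint vertex sets is \emph{complete} if all edges between $P$ and $Q$ are present, \emph{anticomplete} if none is, and \emph{pure} in either case. We say that $(P,Q)$ \emph{covers} the elements of $P\times Q$.

\subsection*{Families of tuples}
Let $G$ be an ordered graph on $N$ vertices, and let $I$ be a finite set of integers. A \emph{family indexed by $I$} is a non-empty set $\cT$ of tuples $u=(u_i)_{i\in I}$ of vertices of $G$. Its \emph{density} is $|\cT|/N^{|I|}$. For $J\subseteq I$, we denote by $u|_J$ the restriction of $u$ to $J$, and we call $\cT|_J=\{u|_J:u\in\cT\}$ a \emph{projection} of $\cT$.

\begin{observation}\label{obs:fix}
Let $\cT$ be a family indexed by $I$ of density at least $\alpha$, and let $S,J\subseteq I$ be disjoint. Then $\cT$ has a subfamily $\cT'$ whose tuples all agree on $S$, such that $\cT'|_J$ has density at least $\alpha$. In particular, taking a projection does not decrease the density.
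\end{observation}

\begin{proof}
Some $|\cT|/N^{|S|}$ or more tuples agree on $S$. At most $N^{|I|-|S|-|J|}$ of them have any given restriction to $J$.
\end{proof}

The \emph{blocks} of $\cT$ are the sets $B_i(\cT)=\{u_i:u\in\cT\}$, for $i\in I$. The family is \emph{separated} if all of $B_i(\cT)$ precedes all of $B_j(\cT)$ whenever $i<j$. A separated family \emph{has a copy of $F$ on $J\subseteq I$} if we can choose a vertex in $B_j(\cT)$ for each $j\in J$ so that the chosen vertices induce a copy of $F$. These vertices need not come from the same tuple.

\section{Flat sets}\label{sec:flat}

\subsection{Definitions and main properties}

\begin{definition}\label{def:flat}
Let $G$ be an ordered graph on $N$ vertices, and let $M\ge1$. A set $E$ of increasing pairs is \emph{$M$-flat} in $G$ if
\begin{itemize}
\item[(F1)] some collection of at most $M^2$ anticomplete pairs covers all of $E$, and
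\item[(F2)] every anticomplete pair covers at most $N^2/M$ elements of $E$.
\end{itemize}
\end{definition}

By (F1), the elements of a flat set are non-edges of $G$. An \emph{$E$-clique} is a tuple $(u_i)_{i\in I}$ such that $(u_i,u_j)\in E$ whenever $i<j$, and its \emph{size} is $|I|$. In particular, every vertex is an $E$-clique of size one. The following theorem is proved in Section~\ref{sec:stars}. It assumes no relation between $M$ and $N$.

\begin{theorem}\label{th:few}
For every ordered star forest $F$, there exist an integer $k\ge2$ and a real $\delta\in(0,1]$ such that the following holds for all sufficiently large $M$. If $G$ is an $F$-free ordered graph on $N$ vertices and $E$ is $M$-flat in $G$, then there are at most $M^{-\delta}N^k$ $E$-cliques of size $k$.
\end{theorem}

Our flat sets will come from the usual greedy covering procedure.

\begin{lemma}\label{lem:greedy}
For every ordered graph $G$ on $N$ vertices and every $M\ge1$, there is a set $L(G,M)$ of increasing pairs such that
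\begin{enumerate}
\item some collection of at most $M$ pure pairs covers all of $L(G,M)$;
\item every pure pair covers at most $N^2/M$ increasing pairs outside $L(G,M)$; and
\item if $M>N^2$, then $L(G,M)$ contains every increasing pair.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $L=\emptyset$. As long as some pure pair covers more than $N^2/M$ increasing pairs outside $L$, add these to $L$. There are at most $M$ steps, which gives (1) and (2). Item (3) follows from (2), since any two distinct singletons form a pure pair.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{th:main}
For all ordered star forests $F_1$ and $F_2$, there exists $\eps>0$ such that every $n$-vertex ordered graph that is $F_1$-free and $\overline{F_2}$-free has a clique or a stable set of size at least $n^{\eps}$.
\end{theorem}

We split the vertex set along a linear-size pure pair whenever the greedy cover provides one. Otherwise some flat set is fairly dense, and we pass to the neighborhood of a vertex in this flat set, as in the proof of Ramsey's theorem by Erd\H{o}s and Szekeres \cite{ES}. Theorem~\ref{th:few} ensures that each flat set is used in this way a bounded number of times.

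\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $F$ be an ordered star forest containing copies of $F_1$ and $F_2$, and let $k$ and $\delta$ be given by Theorem~\ref{th:few}. For $i\ge0$, set
\[
M_i=2^{(k/\delta)2^{i+1}},\qquad\text{so that}\qquad M_{i+1}=M_i^2\quad\text{and}\quad M_i^{-\delta}=2^{-k2^{i+1}}.
\]
Choose $i_0\ge5$ such that Theorem~\ref{th:few} applies to all $M\ge M_{i_0}$ and
\begin{equation}\label{eq:sum}
\sum_{i\ge i_0}4k(i+1)2^{-i}\le \frac12 .
\end{equation}
We set $K=8M_{i_0}$ and $\eps=1/(4\log K)$.

Let $G$ be as in the statement, with $n\ge2$. Both $G$ and $\overline G$ are $F$-free. Let $t\ge i_0$ be the least integer such that $2^t>\log n$, and note that $M_t>n^2$. For each non-empty $Y\subseteq V(G)$ and each $i$, fix a set $L(G[Y],M_i)$ as in Lemma~\ref{lem:greedy}.

\medskip
\noindent{\bf The flat sets at a node.}
We will build a rooted tree, from the root down, whose nodes are non-empty subsets of $V(G)$. The root is $V(G)$, the children of a node are disjoint proper subsets of it, and the leaves are singletons. Each node counts as one of its own ancestors.

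For a node $X$ and $i_0\le i\le t$, let $X^i$ be the ancestor of $X$ closest to the root such that
\[
\lfloor 2^{-i}\log|X^i|\rfloor=\lfloor 2^{-i}\log|X|\rfloor .
\]
Then
\begin{equation}\label{eq:window}
X\subseteq X^i\qquad\text{and}\qquad |X|>2^{-2^i}|X^i| .
\end{equation}
For $i<t$, we also have $X^i\subseteq X^{i+1}$ and $(X^i)^{i+1}=X^{i+1}$. We write $L_i(X)=L(G[X^i],M_i)$. For $i_0\le i<t$, we partition the set
\[
\big(L_{i+1}(X)\setminus L_i(X)\big)\cap (X^i\times X^i)
\]
into the set $E_{i,0}(X)$ of its non-adjacent pairs and the set $E_{i,1}(X)$ of its adjacent pairs. These two sets depend only on $i$ and on the node $X^i$.

\begin{claim}\label{cl:flat}
The set $E_{i,0}(X)$ is $M_i$-flat in $G[X^i]$, and $E_{i,1}(X)$ is $M_i$-flat in $\overline G[X^i]$.
\end{claim}

\begin{proof}
The set $L_{i+1}(X)$ is covered by at most $M_{i+1}=M_i^2$ pure pairs. The anticomplete ones, restricted to $X^i$, cover $E_{i,0}(X)$, which gives (F1). As $E_{i,0}(X)$ is disjoint from $L_i(X)$, (F2) follows from Lemma~\ref{lem:greedy}(2). The same argument applies to $E_{i,1}(X)$, with complete pairs instead of anticomplete pairs.\cqed
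\end{proof}

\noindent{\bf The children of a node.}
Let $X$ be a node with $|X|\ge2$. We consider two cases.

\medskip
\noindent{\it Case 1: each set $E_{i,\sigma}(X)$ has fewer than $2^{-i}|X|^2$ elements in $X\times X$.}

\smallskip
There are at least $|X|^2/4$ increasing pairs in $X$. All of them lie in $L_t(X)$ by Lemma~\ref{lem:greedy}(3), so each lies in $L_{i_0}(X)$ or in some $E_{i,\sigma}(X)$. The latter sets contain at most $2\sum_{i\ge5}2^{-i}|X|^2=|X|^2/8$ of them. Hence $L_{i_0}(X)$ contains at least $|X|^2/8$ of them, and some pure pair $(P,Q)$ covers at least $|X|^2/K$ of them. The children of $X$ are $P\cap X$ and $Q\cap X$. Both have size at least $|X|/K$. We call $X$ a \emph{branching node}.

\medskip
\noindent{\it Case 2: some set $E=E_{i,\sigma}(X)$ has at least $2^{-i}|X|^2$ elements in $X\times X$.}

\smallskip
We choose one such $(i,\sigma)$ and call it the \emph{type} of $X$. Let
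\[
X_u=\{v\in X:(u,v)\in E\}\qquad\text{and}\qquad U(X)=\{u\in X:|X_u|\ge2^{-i-1}|X|\}.
\]
Vertices outside $U(X)$ are the first entry of at most $2^{-i-1}|X|^2$ elements of $E\cap(X\times X)$, so $|U(X)|\ge2^{-i-1}|X|$. Let $j$ be the number of ancestors $Y\ne X$ of $X$ that have type $(i,\sigma)$ and satisfy $Y^i=X^i$. If $j\le k-2$, we choose $u\in U(X)$ so as to minimize the number of $E$-cliques of size $k-j-1$ in $X_u$. Otherwise we choose $u\in U(X)$ arbitrarily. The unique child of $X$ is $X_u$.

\medskip
This completes the construction of the tree. We now fix a path from the root to a leaf.

\begin{claim}\label{cl:rare}
The path does not contain $k$ nodes $Y$ with the same type $(i,\sigma)$ and the same ancestor $Y^i$.
\end{claim}

\begin{proof}
Suppose otherwise, and let $Y_0\supset\dots\supset Y_{k-1}$ be the first $k$ nodes of the path with this type and this ancestor. Let $N=|Y_0^i|$, and let $E$ be their common set $E_{i,\sigma}(Y_j)$. Let $c_j$ be the number of $E$-cliques of size $k-j$ in $Y_j$. By Claim~\ref{cl:flat} and Theorem~\ref{th:few}, we have $c_0\le2^{-k2^{i+1}}N^k$.

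Let $j\le k-2$. We count the $E$-cliques of size $k-j$ in $Y_j$ according to their first vertex. Since $Y_{j+1}$ is contained in the child of $Y_j$, the choice of this child gives $c_j\ge|U(Y_j)|\,c_{j+1}$. Moreover, by \eqref{eq:window},
\[
|U(Y_j)|\ge 2^{-i-1}\cdot2^{-2^i}N\ge2^{-2^{i+1}}N .
\]
It follows that
\[
|Y_{k-1}|=c_{k-1}\le 2^{-k2^{i+1}}\cdot2^{(k-1)2^{i+1}}N=2^{-2^{i+1}}N,
\]
which contradicts \eqref{eq:window}.\cqed
\end{proof}

Let $i_0\le i<t$, so that $2^i\le\log n$. As $X$ runs along the path, $X^i$ takes at most $2^{-i}\log n+1\le2^{1-i}\log n$ values. By Claim~\ref{cl:rare}, the path has at most $4k2^{-i}\log n$ nodes of type $(i,0)$ or $(i,1)$. At each of them, $\log|X|$ decreases by at most $i+1$. By \eqref{eq:sum}, the total decrease at non-branching nodes is at most $\frac12\log n$.

Along the whole path, $\log|X|$ decreases from $\log n$ to $0$, and at a branching node it decreases by at most $\log K$. So the path has at least $2\eps\log n$ branching nodes. As this holds for every path from the root to a leaf, the tree has at least $n^{2\eps}$ leaves.

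Finally, let $\alpha(X)$ and $\omega(X)$ be the largest sizes of a stable set and of a clique in $G[X]$. If $(X_1,X_2)$ is a pure pair inside $X$, then one of these two parameters is at least the sum of its values on $X_1$ and $X_2$, and the other is at least the maximum. Thus
\[
\alpha(X)\omega(X)\ge\alpha(X_1)\omega(X_1)+\alpha(X_2)\omega(X_2).
\]
By induction, $\alpha(X)\omega(X)$ is at least the number of leaves below $X$, for every node $X$. At the root, this gives a clique or a stable set of size at least $n^{\eps}$.
\end{proof}

\subsection{Application to tournaments}

\begin{corollary}\label{cor:nebula}
For every nebula $H$, there exists $\eps>0$ such that every $n$-vertex tournament with no subtournament isomorphic to $H$ has a transitive subtournament on at least $n^{\eps}$ vertices.
\end{corollary}

\begin{proof}
Order $H$ so that its backedge graph is an ordered star forest $F_1$, and let $F_2$ be obtained from $F_1$ by reversing the order. The backedge graph of $H$ for the reverse ordering is $\overline{F_2}$.

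Let $T$ be an $n$-vertex tournament with no subtournament isomorphic to $H$, and let $G$ be its backedge graph for an arbitrary ordering. A tournament is determined by its ordered backedge graph, so $G$ is $F_1$-free and $\overline{F_2}$-free. By Theorem~\ref{th:main}, $G$ has a clique or a stable set of size at least $n^\eps$. The arcs inside this set all go backward or all go forward, so it induces a transitive subtournament.
\end{proof}

\section{Star forests in flat sets}\label{sec:stars}

This section is devoted to the proof of Theorem~\ref{th:few}. Given many $E$-cliques, we first show how to find a single star in the blocks of the family they form. We then make the blocks sparse to each other, so that several stars can be chosen one after the other.

\subsection{Private elements in set systems}

Given sets $(W_c)_{c\in C}$ and $S\subseteq C$, we write $W_S=\bigcup_{c\in S}W_c$. The next lemma finds either a redundant set, or $r$ sets of comparable sizes, each with many elements of its own.

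\begin{lemma}\label{lem:private}
Let $r\ge1$ and $s\ge0$ be integers, and let $D>1$. Let $(W_c)_{c\in C}$ be sets of size less than $D^s$, where $C$ is finite and $|C|\ge2r^s-1$. Then one of the following holds.
\begin{itemize}
\item[(a)] There is $c\in C$ such that $W_c\subseteq W_{C\setminus\{c\}}$.
\item[(b)] There are $j\in[s]$ and disjoint sets $R,S\subseteq C$ with $|R|=r$ such that, for every $c\in R$,
\[
|W_c\setminus W_S|<D^j\qquad\text{and}\qquad|W_c\setminus W_{(R\cup S)\setminus\{c\}}|\ge D^{j-1}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $s$. If $s=0$, all the sets are empty and (a) holds. Let $s\ge1$. We may assume that (b) fails for $j=s$ and $S=\emptyset$. Then every $r$-subset $R$ of $C$ has an element $c$ with $|W_c\setminus W_{R\setminus\{c\}}|<D^{s-1}$. By averaging, there are an $(r-1)$-subset $S_0$ of $C$ and a set $C'\subseteq C\setminus S_0$ such that $|W_c\setminus W_{S_0}|<D^{s-1}$ for all $c\in C'$, and
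\[
|C'|\ge\binom{|C|}{r}\Big/\binom{|C|}{r-1}=\frac{|C|-r+1}{r}\ge2r^{s-1}-1 .
\]
We apply the induction hypothesis to $(W_c\setminus W_{S_0})_{c\in C'}$. Outcome (a) for these sets implies (a) for the original ones. Outcome (b) implies (b), with $S\cup S_0$ in place of $S$.
\end{proof}

\subsection{Finding one star}

We start from pairwise anticomplete sets in the positions of the leaves. A candidate center either has a neighbor in each of them, which gives the star, or misses one of them entirely. This alternative is used for galaxies in \cite{BCC}, and for ordered stars along a Hamiltonian path in \cite{DER}. In the second case, we combine the missed sets into sets that dominate one block and have no edge to the others, which lets us add a leaf to a smaller star. This way of adding leaves is due to Scott, Seymour, and Spirkl \cite{SSS}, who build the dominating sets from single vertices. Here (F1) allows us to build them from only $M^{O(1)}$ pieces, so that our losses depend on $M$ and not on $N$.

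\begin{lemma}\label{lem:star}
For every ordered star $\Sigma$, there exist an integer $k\ge1$ and a real $\delta\in(0,1]$ such that the following holds for all sufficiently large $M$. Let $E$ be $M$-flat in an ordered graph $G$, and let $\cT$ be a separated family of $E$-cliques, with at least $k$ indices and density at least $M^{-\delta}$. Then $\cT$ has a copy of $\Sigma$ on some set of indices.
\end{lemma}

\begin{proof}
We use induction on the number $d$ of leaves of $\Sigma$. If $d=0$, we can take $k=\delta=1$. Let $d\ge1$, and assume that $p$ leaves precede the center and $q=d-p$ leaves follow it. Choose $r$ and $\delta'$ so that the statement holds, with these values in place of $k$ and $\delta$, for every ordered star with $d-1$ leaves. We set
\[
s=\lceil4dr/\delta'\rceil,\qquad k=d+2dr^s,\qquad\delta=\delta'/4,\qquad D=M^{\delta'/(2r)} .
\]
Let $N=|V(G)|$. After taking a projection, we may assume that $\cT$ is indexed by $[k]$. Let $A$ consist of the first $p$ and the last $q$ indices.

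Using (F1), fix a collection of at most $M^2$ anticomplete pairs, and assign to each element of $E$ a member of the collection that covers it. For $u\in\cT$ and distinct $a,b\in A$, consider the member assigned to the increasing pair formed by $u_a$ and $u_b$, and let $P_{ab}(u)$ be its side containing $u_a$. For $a\in A$, we define
\[
X_a(u)=B_a(\cT)\cap\bigcap_{b\in A\setminus\{a\}}P_{ab}(u)\qquad\text{and}\qquad\Omega_a=\{X_a(u):u\in\cT\}.
\]
(If $d=1$, then $X_a(u)=B_a(\cT)$.) We have $u_a\in X_a(u)$, and for each $u$ the sets $X_a(u)$, $a\in A$, are pairwise anticomplete. Moreover, $|\Omega_a|\le M^{2(d-1)}<D^s$.

Suppose that for some $u\in\cT$ and $c\in[k]\setminus A$, the vertex $u_c$ has a neighbor in each $X_a(u)$. Then $u_c$ and these neighbors form a copy of $\Sigma$ on $A\cup\{c\}$. So we may assume that this never happens. By the pigeonhole principle, for each $u\in\cT$ there are then $a\in A$ and $C\subseteq[k]\setminus A$ with $|C|\ge2r^s$ such that
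\begin{equation}\label{eq:miss}
\text{for every $c\in C$, the vertex $u_c$ has no neighbor in $X_a(u)$.}
\end{equation}
We apply Lemma~\ref{lem:private} to the sets
\[
W_c(u)=\{X\in\Omega_a:u_c\text{ has a neighbor in }X\},\qquad c\in C .
\]
We label $u$ by $(a,C,c)$ in outcome (a), and by $(a,R,S,j)$ in outcome (b). The number of labels is at most some $\kappa$ depending only on $k$ and $s$. Hence the tuples with some fixed label form a subfamily of density at least $M^{-\delta}/\kappa$.

If this label is $(a,C,c)$, let $S=C\setminus\{c\}$ and $J=\{a,c\}$. If it is $(a,R,S,j)$, let $J=R$. By Observation~\ref{obs:fix}, there is a family $\cT'$ of tuples with this label, all agreeing on $S$, such that $\cT'|_J$ has density at least $M^{-\delta}/\kappa$. The set
\[
\Omega=\Omega_a\setminus\bigcup_{i\in S}W_i(u)
\]
is then the same for all $u\in\cT'$.

\medskip
\noindent{\it Case 1: the label is $(a,C,c)$.}

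\smallskip
Let $P\subseteq B_a(\cT)$ be the union of the members of $\Omega$, and let $Q=B_c(\cT')$. For every $u\in\cT'$, outcome (a) says that $W_c(u)\cap\Omega=\emptyset$, so $u_c$ has no neighbor in $P$. Thus $(P,Q)$ is anticomplete. By \eqref{eq:miss}, we also have $X_a(u)\in\Omega$, and hence $u_a\in P$. It follows that $(P,Q)$ or $(Q,P)$ covers all of $\cT'|_{\{a,c\}}$, which consists of at least $M^{-\delta}N^2/\kappa$ elements of $E$. For large $M$, this contradicts (F2).

\medskip
\noindent{\it Case 2: the label is $(a,R,S,j)$.}

\smallskip
For each $c\in R$, let $Z_c$ be a random subset of $\Omega$ containing each member with probability $\pi=1/(2rD^j)$, all choices being independent. Let $Y_c\subseteq B_a(\cT)$ be the union of the members of $Z_c$. We say that $u\in\cT'|_R$ \emph{survives} if the following holds for every $c\in R$:
\begin{equation}\label{eq:survive}
\text{$u_c$ has a neighbor in $Y_c$, and no $u_{c'}$ with $c'\in R\setminus\{c\}$ has one.}
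\end{equation}

Fix $u$ and $c$. By outcome (b), the set $\Omega\cap\bigcup_{c'\in R}W_{c'}(u)$ has fewer than $rD^j$ members, and at least $D^{j-1}$ of them belong to $W_{c'}(u)$ only for $c'=c$. If $Z_c$ contains one of the latter and no other member of this set, then \eqref{eq:survive} holds. So \eqref{eq:survive} has probability at least
\[
D^{j-1}\pi(1-\pi)^{rD^j}\ge D^{j-1}\pi(1-\pi rD^j)=\frac1{4rD}.
\]
These events are independent for distinct $c$. Hence, for some choice of the sets $Z_c$, the surviving tuples form a family $\cU$ indexed by $R$ of density at least
\[
(4rD)^{-r}\cdot M^{-\delta}/\kappa=(4r)^{-r}M^{-3\delta'/4}/\kappa\ge M^{-\delta'},
\]
provided that $M$ is large. By \eqref{eq:survive}, every vertex of $B_c(\cU)$ has a neighbor in $Y_c$, and $Y_c$ is anticomplete to all other blocks of $\cU$.

Assume that $a$ is one of the first $p$ indices; the other case is symmetric. Then $p\ge1$, so the first vertex of $\Sigma$ is a leaf. Let $\Sigma'$ be obtained by deleting it. By induction, $\cU$ has a copy of $\Sigma'$. Its center lies in some block $B_c(\cU)$, and thus has a neighbor $x\in Y_c$. The vertex $x$ is adjacent to no other vertex of the copy. It precedes all of them, since $x\in B_a(\cT)$ and $a<\min R$. Adding $x$ gives a copy of $\Sigma$, as required.
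\end{proof}

\subsection{Making the blocks sparse}

This step does not use flatness. It adapts to families of tuples the embedding argument of Erd\H{o}s and Hajnal \cite{EH}. Throughout, $G$ is an ordered graph on $N$ vertices. A family is \emph{stable} if none of its tuples has two adjacent entries. For distinct indices $a,c$ of a separated family $\cT$, we denote by $e_{ac}(\cT)$ the number of edges between $B_a(\cT)$ and $B_c(\cT)$, divided by $N^2$. This quantity cannot increase when we pass to a subfamily.

\begin{lemma}\label{lem:vertex}
Let $\cT$ be a stable separated family indexed by $[k]$ of density at least $\alpha$, where $0<\alpha\le2^{-k-1}$. Let $a,c\in[k]$ be distinct, and let $\Lambda\ge1$. Then $\cT$ has a subfamily $\cT'$ for which one of the following holds.
\begin{itemize}
\item[(i)] The density of $\cT'$ is at least $\alpha^4$, and $e_{ac}(\cT')\le\alpha^{4\Lambda}$.
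\item[(ii)] The density of $\cT'$ is at least $\alpha^{8\Lambda}$, and some $x\in B_a(\cT)$ is adjacent to all of $B_c(\cT')$ and has no neighbor in $B_i(\cT')$ for any $i\notin\{a,c\}$.
\end{itemize}
\end{lemma}

\begin{proof}
As long as there are $J\subseteq[k]$ and $z\in V(G)^J$ such that $z$ is the restriction of at least one but fewer than $\alpha^2N^{k-|J|}$ of the remaining tuples, we delete these tuples. Each pair $(J,z)$ is used at most once, so we delete at most $2^k\alpha^2N^k\le\alpha N^k/2$ tuples. We are left with a subfamily $\cU$ of density at least $\alpha^2$ such that
\begin{equation}\label{eq:extend}
\text{each $z\in\cU|_J$ is the restriction of at least $\alpha^2N^{k-|J|}$ tuples of $\cU$,}
\end{equation}
for every $J\subseteq[k]$.

Let $R=[k]\setminus\{a,c\}$. For $z\in\cU|_R$, let $\cU_z$ be the set of all $u\in\cU$ such that $(u_a,u_c)=(w_a,w_c)$ for some $w\in\cU$ with $w|_R=z$. Applying \eqref{eq:extend} to $R$ and then to $\{a,c\}$ shows that $\cU_z$ has density at least $\alpha^4$. We may therefore assume that $e_{ac}(\cU_z)>\alpha^{4\Lambda}$ for every $z$, as otherwise (i) holds.

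Let $xv$ be an edge with $x\in B_a(\cU_z)$ and $v\in B_c(\cU_z)$. The vertex $x$ appears together with $z$ in a tuple of $\cU$, so it is adjacent to no entry of $z$. The vertex $v$ also appears together with $z$ in a tuple of $\cU$. By \eqref{eq:extend}, there are thus at least $\alpha^2N$ tuples $u\in\cU$ with $u|_R=z$ and $u_c=v$. There are at least $\alpha^2N^{k-2}$ choices for $z$, so we obtain at least
\[
\alpha^2N^{k-2}\cdot\alpha^{4\Lambda}N^2\cdot\alpha^2N\ge\alpha^{8\Lambda}N^{k+1}
\]
pairs $(x,u)\in B_a(\cT)\times\cU$ such that $x$ is adjacent to $u_c$ and to no $u_i$ with $i\in R$. Some $x$ belongs to at least $\alpha^{8\Lambda}N^k$ of these pairs, and the corresponding tuples form a family satisfying (ii).
\end{proof}

\begin{lemma}\label{lem:sparse}
For every ordered forest $F$ and every integer $\ell\ge1$, there exist integers $k,\Lambda_0\ge1$ with the following property. Let $G$ be $F$-free, and let $\cT$ be a stable separated family indexed by $[k]$ of density at least $\alpha$, where $0<\alpha\le2^{-k-1}$. Then there are $\beta\in[\alpha^{\Lambda_0},\alpha]$, a subfamily $\cT'$ of density at least $\beta$, and a set $I$ of $\ell$ indices such that $e_{ac}(\cT')\le\beta^4$ for all distinct $a,c\in I$.
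\end{lemma}

\begin{proof}
By adding a vertex with one neighbor in each component, we may assume that $F$ is a tree on $h\ge2$ vertices. Choose $k$ so that every graph on $k$ vertices has a stable set of size $h$ or a clique of size $\ell$. Let $m=\binom k2$, and define
\[
\Lambda_m=4\qquad\text{and}\qquad\Lambda_t=\Lambda_{t+1}(8\Lambda_{t+1})^h\quad\text{for }0\le t<m .
\]

\begin{claim}\label{cl:onepair}
Let $\cU\subseteq\cT$ have density at least $\gamma$, where $0<\gamma\le\alpha$. Let $\Lambda\ge1$, and let $J$ be a set of $h$ indices. Then there are $\gamma'\in[\gamma^{(8\Lambda)^h},\gamma]$, a subfamily $\cU'\subseteq\cU$ of density at least $\gamma'$, and distinct $a,c\in J$ such that $e_{ac}(\cU')\le(\gamma')^{\Lambda}$.
\end{claim}

\begin{proof}
Identify $V(F)$ with $J$, preserving the order. As $F$ is a tree, we can list $J$ as $a_1,\dots,a_h$ so that for each $i<h$, the vertex $a_i$ has exactly one neighbor $c_i$ among $a_{i+1},\dots,a_h$. Let $\gamma_i=\gamma^{(8\Lambda)^{i-1}}$ and $\cU_1=\cU$.

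For $i=1,\dots,h-1$ in turn, we apply Lemma~\ref{lem:vertex} to $\cU_i$, with $\gamma_i,a_i,c_i$ in place of $\alpha,a,c$. In outcome (i), the claim holds with $\gamma'=\gamma_i^4$. In outcome (ii), we obtain a vertex $x_i\in B_{a_i}(\cU_i)$ and a subfamily $\cU_{i+1}$ of density at least $\gamma_{i+1}$, and we continue.

Suppose that (ii) occurs every time, and choose any $x_h\in B_{a_h}(\cU_h)$. For $i<j$ we have $x_j\in B_{a_j}(\cU_{i+1})$, so $x_j$ is adjacent to $x_i$ if and only if $a_j=c_i$. Since $\cT$ is separated, $x_1,\dots,x_h$ induce a copy of $F$, a contradiction.\cqed
\end{proof}

Let $t\le m$ be maximum such that there exist $\beta\in(0,\alpha]$ with $\beta^{\Lambda_t}\ge\alpha^{\Lambda_0}$, a subfamily $\cT'$ of density at least $\beta$, and a graph $\Gamma$ on $[k]$ with $t$ edges, satisfying
\[
e_{ac}(\cT')\le\beta^{\Lambda_t}\qquad\text{for every edge $ac$ of $\Gamma$.}
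\]
These objects exist for $t=0$, with $\beta=\alpha$.

Suppose that $\Gamma$ has a stable set $J$ of size $h$, so that $t<m$. We apply Claim~\ref{cl:onepair} to $\cT'$ and $J$, with $\gamma=\beta$ and $\Lambda=\Lambda_{t+1}$. The resulting $\gamma'$ satisfies $(\gamma')^{\Lambda_{t+1}}\ge\beta^{\Lambda_t}$. Hence $\gamma'$, $\cU'$, and the graph $\Gamma+ac$ contradict the maximality of $t$.

So $\Gamma$ has a clique $I$ of size $\ell$. Since $\alpha^{\Lambda_0}\le\beta^{\Lambda_t}\le\beta^4\le\beta$, the lemma follows.
\end{proof}

\subsection{Assembling the stars}

It remains to combine stars found in mutually sparse blocks. We do this with Ramsey's theorem, as in \cite{Cho18}.

\begin{proof}[Proof of Theorem~\ref{th:few}]
Let $F$ have $h$ vertices and components $\Sigma_1,\dots,\Sigma_m$. Choose $k_1\ge h$ and $\delta_1\in(0,1]$ so that Lemma~\ref{lem:star} holds with these values for every $\Sigma_g$. By $m$ applications of Ramsey's theorem, there is an integer $\ell$ with the following property: if for each $g\in[m]$ the $|V(\Sigma_g)|$-subsets of an $\ell$-set are colored with two colors, then some $k_1$-subset is monochromatic for each of the $m$ colorings. Let $k_2$ and $\Lambda_0$ be given by Lemma~\ref{lem:sparse} for $F$ and $\ell$. We set
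\[
k=2k_2,\qquad\delta=\frac{\delta_1}{2\Lambda_0},\qquad\eta=2^{-1-h2^\ell}.
\]

Let $M$ be large, and suppose that the family of all $E$-cliques indexed by $[k]$ has density more than $M^{-\delta}$. Using Observation~\ref{obs:fix}, we fix the entries of even index and project on the odd indices. The entries of an $E$-clique increase, so the resulting family is separated. It is stable by (F1), and it has $k_2$ indices and density at least $M^{-\delta}$.

By Lemma~\ref{lem:sparse} and another projection, we obtain a real $\beta$ with
\[
M^{-\delta_1/2}\le\beta\le M^{-\delta}
\]
and a separated family $\cT_1$ of $E$-cliques, indexed by a set $I$ of size $\ell$, such that $\cT_1$ has density at least $\beta$ and $e_{ac}(\cT_1)\le\beta^4$ for all distinct $a,c\in I$. As $M$ is large, we have
\begin{equation}\label{eq:large}
\ell^2\beta^2\le\beta/2,\qquad\eta\beta\ge M^{-\delta_1},\qquad\text{and}\qquad h^2\beta^2\le\eta\beta/2 .
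\end{equation}

For distinct $a,c\in I$, at most $\beta^2N$ vertices of $B_a(\cT_1)$ have more than $\beta^2N$ neighbors in $B_c(\cT_1)$. We delete every tuple containing such a vertex, for any $a$ and $c$. This removes at most $\ell^2\beta^2N^\ell$ tuples. The remaining family $\cT_2$ has density at least $\beta/2$, and
\begin{equation}\label{eq:degree}
\text{each vertex of a block of $\cT_2$ has at most $\beta^2N$ neighbors in any other block.}
\end{equation}

Next, consider the pairs $(g,J)$ with $g\in[m]$, $J\subseteq I$, and $|J|=|V(\Sigma_g)|$. Initially they are all unmarked, and the current family is $\cT_2$. Suppose that for some unmarked pair $(g,J)$, some subfamily containing at least half of the current tuples has no copy of $\Sigma_g$ on $J$. Then we pass to this subfamily, mark $(g,J)$, and repeat. This process ends after at most $h2^\ell$ steps, with a family $\cT_3$ of density at least $\eta\beta$ such that
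\begin{itemize}
\item if $(g,J)$ is marked, then $\cT_3$ has no copy of $\Sigma_g$ on $J$, and
\item if $(g,J)$ is unmarked, then every subfamily with at least half of the tuples of $\cT_3$ has a copy of $\Sigma_g$ on $J$.
\end{itemize}

By the choice of $\ell$, there is $I'\subseteq I$ of size $k_1$ such that for each $g$, the pairs $(g,J)$ with $J\subseteq I'$ are all marked or all unmarked. By \eqref{eq:large}, Lemma~\ref{lem:star} applies to $\cT_3|_{I'}$, and gives a copy of $\Sigma_g$ on some $J\subseteq I'$. So all these pairs are unmarked.

Identify $V(F)$ with $h$ elements of $I'$, preserving the order, and let $J_g$ be the set corresponding to $\Sigma_g$. For $g=1,\dots,m$ in turn, we choose a copy of $\Sigma_g$ on $J_g$ as follows. Let $X$ be the set of vertices chosen so far. They lie in blocks of $\cT_3$ with indices outside $J_g$. By \eqref{eq:degree}, there are at most $h^2\beta^2N^\ell$ tuples $u\in\cT_3$ such that $u_c$ has a neighbor in $X$ for some $c\in J_g$. By \eqref{eq:large}, the other tuples make up at least half of $\cT_3$. The family they form thus has a copy of $\Sigma_g$ on $J_g$, and this copy is anticomplete to $X$.

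Since $\cT_3$ is separated, the $m$ chosen stars together induce a copy of $F$. This contradicts the assumption that $G$ is $F$-free.
\end{proof}

\section{Discussion}\label{sec:discussion}

The exponent $\eps$ in Theorem~\ref{th:main} and Corollary~\ref{cor:nebula} can be computed from the proof, but it is extremely small, because of the induction in Lemma~\ref{lem:star} and the repeated use of Ramsey's theorem. It would be interesting to know whether $1/\eps$ can be taken polynomial in the number of vertices of the nebula.

\medskip

We do not know whether Theorem~\ref{th:main} holds for all ordered forests. Our argument uses the shape of the components only in Lemma~\ref{lem:star}. A proof of that lemma for all ordered trees would therefore extend the theorem to all ordered forests, and Corollary~\ref{cor:nebula} to all tournaments with an acyclic backedge graph. The obstacle is the derivation of \eqref{eq:miss}, which relies on the center of a star being adjacent to all its other vertices.

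\end{document}
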